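# The isomorphism problem for generalized Baumslag–Solitar groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether two finite graphs of infinite cyclic groups have isomorphic fundamental groups. More precisely, every computably enumerable equivalence relation on $\mathbb N$ is the isomorphism relation of a sequence of one-vertex generalized Baumslag–Solitar groups. The presentations in the sequence differ in a single exponent, which runs through a geometric progression. All of them are Rips–Sela JSJ decompositions.

## 1. Introduction

A *generalized Baumslag–Solitar (GBS) group* is the fundamental group of a finite graph of groups whose vertex and edge groups are all infinite cyclic. Forester [F03] showed that, under mild hypotheses, the defining graph is a cyclic JSJ decomposition in the sense of Rips and Sela [RS]. Alonso [Al] extended this to *quadratic Baumslag–Solitar groups*, in which surface vertex groups are also allowed.

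A main purpose of JSJ decompositions is to decide isomorphism. For these groups the decomposition is given, but it is far from unique. The *isomorphism problem for GBS groups* asks for an algorithm that decides whether two such graphs define isomorphic groups. It is a long-standing open problem; see [CF] and, for its status in 2026, [AC].

### Previous results

Algorithms are known in the following cases.

- Groups with no integral moduli other than $\pm1$ (Forester [F06]).
- Groups whose outer automorphism group contains no non-abelian free group (Levitt [L07]).
- Graphs of first Betti number at most one, and graphs with no mobile edge (Clay–Forester [CF]).
- Graphs with one mobile edge (Dudkin [Du]), and certain roses (Wang [Wa]).
- Controlled one-vertex graphs, graphs with one quasi-conjugacy class and full-support gaps, and graphs with one vertex and two edges (Ascari–Casals-Ruiz–Kazachkov [ACK1, ACK2, ACK3]).
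- Random graphs with many edges, with high probability (Ascari–Caraceni [AC]).

The strongest general results are in [ACK1]. That paper reduces the isomorphism problem for large classes of cyclic JSJ decompositions to the GBS case. It also shows that graphs defining the same GBS group are joined by a sequence of moves with a computably bounded number of vertices and edges. A computable bound on the labels in these sequences would therefore solve the problem.

On the negative side, Levitt [L08] proved undecidability for [free abelian]-by-free groups, where the vertex groups have higher rank.

### New results

We settle the problem in the negative. Write $\mathbb N=\{0,1,2,\dots\}$.

**Theorem A.** *Let $E$ be a computably enumerable equivalence relation on $\mathbb N$. There are integers $\alpha,\beta,n_0$ and $m_1,n_1,\dots,m_N,n_N$, all at least $2$, such that the GBS groups*
$$G_k=\big\langle a,s_0,\dots,s_N \ \big|\ s_0\,a^{\alpha\beta^k}s_0^{-1}=a^{n_0},\quad s_i\,a^{m_i}s_i^{-1}=a^{n_i}\ \ (1\le i\le N)\big\rangle$$
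*satisfy $G_k\cong G_{k'}$ if and only if $k\mathrel E k'$.*

Isomorphism of finitely presented groups is computably enumerable, so the hypothesis on $E$ is also necessary.

**Corollary B.**

1. *The isomorphism problem for GBS groups is undecidable. There is even a fixed GBS group $G$ such that no algorithm decides whether a given GBS group is isomorphic to $G$.*
2. *There is an algorithm that assigns to each finite presentation a one-vertex GBS graph, so that two presentations define isomorphic groups if and only if the assigned graphs do.*
3. *The isomorphism problem is undecidable for quadratic Baumslag–Solitar groups and for graphs of free groups with cyclic edge groups, even when the inputs are Rips–Sela JSJ decompositions.*

In particular, the labels in the sequences of [ACK1] admit no computable bound. We deduce Theorem A from the following realization of matrix orbit problems.

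**Theorem C.** *Given finitely many generators of a group $\Lambda\le GL_d(\mathbb Z)$, $d\geq1$, one can compute distinct primes $p_1,q_1,\dots,p_d,q_d$ and integers $m_0,n_0,\dots,m_N,n_N\ge2$ with the following property. For $x=\prod_h p_h^{a_h}q_h^{b_h}$ with $a_h,b_h\in\mathbb N$, put $\operatorname{vec}(x)=(a_h-b_h)_h\in\mathbb Z^d$ and*
$$G(x)=\big\langle a,s_0,\dots,s_N \ \big|\ s_0\,a^{m_0x}s_0^{-1}=a^{n_0},\quad s_i\,a^{m_i}s_i^{-1}=a^{n_i}\ \ (1\le i\le N)\big\rangle .$$
*Then $G(x)\cong G(x')$ if and only if $\operatorname{vec}(x')\in\Lambda\cdot\operatorname{vec}(x)$.*

### The idea

We build a graph with two main vertices $L$ and $R$, joined by an edge called the *bridge*. There are also several *tokens*. Each is a solvable Baumslag–Solitar group attached to $L$ or $R$, and it can be slid across the bridge.

The label of the bridge at $L$ stores a vector, written in primes belonging to a token at $L$. When two tokens are at $L$, the vector can be rewritten in the primes of the other token, and this applies a matrix to it. If three tokens could act at $L$ together, information about the vector would be lost. The label of the bridge at $R$ prevents this, because it is invertible only while at most two tokens are absent from $R$.

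The main task is to show that no other isomorphisms exist. For this we construct a new invariant of deformations in Section 5.

Treating edges as relations in a commutative monoid is an idea found in Weiß [We] and in the affine representation of [ACK1]. The passage to one vertex is a variant of a reduction in [ACK1]. Section 7 adapts Mihailova's construction [Mi], whose use for matrix orbits is due to Bogopolski, Martino and Ventura [BMV]. The only substantial results used in the proofs of Theorems A and C are Forester's deformation theorem and Higman's embedding theorem.

## 2. Labelled graphs

A *labelled graph* is a finite graph, with loops and multiple edges allowed, in which each of the two ends of each edge carries a non-zero integer. We write $(v,m)$ for an end at the vertex $v$ with label $m$, and $(u,m)\text{—}(v,n)$ for an edge.

A connected labelled graph $\Gamma$ defines a GBS group $\pi_1(\Gamma)$. It has a generator $a_v$ for each vertex and a generator $s_e$ for each edge. An edge $e=(u,m)\text{—}(v,n)$ gives the relation $s_ea_u^ms_e^{-1}=a_v^n$, and $s_e=1$ for the edges of a maximal tree.

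The following moves preserve the group.

- A *sign change* negates both labels of an edge, or all labels at a vertex.
- A *collapse* applies to an edge $\varepsilon=(w,1)\text{—}(u,m)$ with $w\ne u$. It deletes $\varepsilon$ and $w$, and replaces every other end $(w,n)$ by $(u,mn)$.
- An *expansion* is the inverse of a collapse.

Two labelled graphs are *equivalent* if, up to isomorphism, they are related by a finite sequence of these moves.

Given an edge $e=(u,m)\text{—}(v,n)$, a *slide* over $e$ replaces an end $(u,km)$ of an edge other than $e$ by $(v,kn)$. A slide is an expansion followed by a collapse.

**Theorem 2.1** (Forester [F02, F03]; see [CF, §2.2]). *If two connected labelled graphs define isomorphic groups, other than $\mathbb Z$, $\mathbb Z^2$ and the Klein bottle group, then they are equivalent.*

### Levels

For a finite set $S$ of primes, let $\nu_S(m)$ be the number of prime factors of $m$ that lie in $S$, counted with multiplicity. An *$S$-level function* on a connected labelled graph is a function $\ell$ from its vertices and edges to $\mathbb N$, with minimum $0$, such that
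$$\ell(e)=\ell(v)+\nu_S(m)\qquad\text{for every end }(v,m)\text{ of every edge }e .$$
There is at most one such function, and sign changes do not affect it. The level of an edge is at least that of its endpoints.

**Lemma 2.2.** *Let $\Delta'$ be obtained from $\Delta$ by collapsing $\varepsilon=(w,1)\text{—}(u,m)$. Then $\Delta$ has an $S$-level function if and only if $\Delta'$ does. The function on $\Delta'$ is the restriction of the one on $\Delta$, and $\ell(w)=\ell(\varepsilon)=\ell(u)+\nu_S(m)$.*

*Proof.* The last formula is exactly the condition at the two ends of $\varepsilon$. Given this formula, the condition at an end $(w,n)$ is equivalent to the condition at its replacement $(u,mn)$. Since $\ell(w)\ge\ell(u)$, the minimum is unchanged. ∎

### Passing to one vertex

Let $\Gamma,\Gamma'$ be connected labelled graphs with the same vertex set. Choose distinct primes $\rho_v$, one for each vertex, that divide no label of either graph. Let $\operatorname{Rose}(\Gamma)$ have one vertex, and a loop with labels $\rho_um$ and $\rho_vn$ for each edge $(u,m)\text{—}(v,n)$ of $\Gamma$. Define $\operatorname{Rose}(\Gamma')$ likewise.

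**Lemma 2.3.**

1. *If slides transform $\Gamma$ into $\Gamma'$, keeping the names of the vertices, then slides transform $\operatorname{Rose}(\Gamma)$ into $\operatorname{Rose}(\Gamma')$.*
2. *If $\operatorname{Rose}(\Gamma)$ and $\operatorname{Rose}(\Gamma')$ are equivalent, then so are $\Gamma$ and $\Gamma'$.*

*Proof.* (1) The slide from $(u,km)$ to $(v,kn)$ becomes the slide from the label $k\rho_um$ to the label $k\rho_vn$.

(2) Let $S=\{\rho_v\}$. Each rose has an $S$-level function, equal to $0$ on the vertex and $1$ on the edges. By Lemma 2.2, every graph $\Delta$ equivalent to the roses has an $S$-level function. Define a labelled graph $\Delta^\sharp$ as follows.

- Take one copy of the level-$0$ subgraph for each $\rho\in S$. Write $v^\rho$ for the copies of a vertex $v$.
- Add one copy of each vertex and edge of level $1$. Ends at vertices of level $1$ are unchanged.
- An end of a level-$1$ edge at a level-$0$ vertex has the form $(v,\rho n)$ for a unique $\rho\in S$. Replace it by $(v^\rho,n)$.

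Vertices and edges of higher level are discarded. Then $\operatorname{Rose}(\Gamma)^\sharp\cong\Gamma$, and likewise for $\Gamma'$. It remains to show that a move on $\Delta$ changes $\Delta^\sharp$ by moves. A sign change induces sign changes. Consider the collapse of $\varepsilon=(w,1)\text{—}(u,m)$.

If $\ell(\varepsilon)=0$, then $\nu_S(m)=0$. The effect on $\Delta^\sharp$ is to collapse the disjoint edges $(w^\rho,1)\text{—}(u^\rho,m)$ for all $\rho\in S$.

If $\ell(\varepsilon)=1$, the effect is to collapse the single copy of $\varepsilon$. This is immediate when $\ell(u)=1$. When $\ell(u)=0$, write $m=\rho m'$. An end $(w,n)$ of another level-$1$ edge then becomes $(u^\rho,m'n)$, whether we collapse before or after applying $\sharp$.

If $\ell(\varepsilon)\ge2$, then $w$ and all edges at $w$ have level at least $2$, so $\Delta^\sharp$ is unchanged. ∎

## 3. The construction

Fix a finitely generated group $\Lambda\le GL_d(\mathbb Z)$. Choose $r\ge3$ and matrices $g_{ij}\in\Lambda$, for $1\le i<j\le r$, which generate $\Lambda$ and satisfy $g_{1j}=1$ for all $j>1$. Put
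$$J=\{1,\dots,r\},\qquad I=J\sqcup\{L,R\}.$$
The elements of $J$ are the *tokens*. Let $P$ be a set of distinct odd primes, named
$$c,\qquad t_j,\qquad p_{jh},\ q_{jh}\qquad(j\in J,\ 1\le h\le d).$$
We call the $p_{jh}$ and $q_{jh}$ *data primes*. Let $M$ be the multiplicative monoid of positive integers generated by $P$. It is the free commutative monoid on $P$. For $z\in\mathbb Z^d$ put
$$\xi_j(z)=\prod_{h=1}^d p_{jh}^{\max(z_h,0)}\,q_{jh}^{\max(-z_h,0)}\in M .$$
For $i<j$ put $T_{ij}=\prod_{l\in J\setminus\{i,j\}}t_l$. Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis of $\mathbb Z^d$.

To each element of $I$ we associate a finite set of relations on $M$:
$$
\begin{aligned}
\mathcal R_j:\quad & t_j=1;\\[3pt]
\mathcal R_L:\quad & c=1,\qquad t_j\,p_{jh}q_{jh}=t_j,\qquad t_it_j\,p_{ih}=t_it_j\,\xi_j(g_{ij}\mathbf e_h);\\[3pt]
\mathcal R_R:\quad & p_{jh}=1,\qquad q_{jh}=1,\qquad T_{ij}\,c^2=T_{ij}.
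\end{aligned}
$$
In the last two lines the indices take all possible values, with $i<j$ wherever both occur.

For $C\subseteq I$, let $M_C$ be the quotient monoid of $M$ by the relations $\bigcup_{v\in C}\mathcal R_v$. For $A,B\subseteq J$, define the groups of units
$$U_A=(M_{A\cup\{L\}})^\times,\qquad V_B=(M_{B\cup\{R\}})^\times .$$
Inclusions of subsets induce homomorphisms between these groups. We use the same symbol for an element of $M$ and for its images in quotients.

**Lemma 3.1.**

1. *If $C\subseteq J$, then $M_C$ has no unit other than $1$.*
2. *The group $U_\varnothing$ is trivial. If $j\in A$ and $|A|\le2$, then $\xi_j$ induces an isomorphism $\mathbb Z^d\to U_A$. For $i<j$ we have $\xi_i(z)=\xi_j(g_{ij}z)$ in $U_{\{i,j\}}$.*
3. *If $|J\setminus B|\le2$, then $V_B=\{1,c\}$ has order two. Otherwise $V_B$ is trivial. In particular $V_\varnothing$ is trivial.*
4. *The monoids $M_{\{v\}}$, for $v\in I$, are pairwise non-isomorphic as sets with an action of $M$.*

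*Proof.* (1) This monoid is free commutative.

(2) Let $j\notin A$. In each defining relation of $M_{A\cup\{L\}}$, the prime $t_j$ divides both sides or neither side. So a chain of applications of relations that starts at an element prime to $t_j$ stays prime to $t_j$, and uses no relation containing $t_j$. In particular, all representatives of units are prime to $t_j$. We may therefore compute $U_A$ after deleting the generators $t_j$ with $j\notin A$ and all relations containing them.

Now eliminate $c$ and the $t_j$ with $j\in A$, which all equal $1$. The remaining generators are the data primes, and the remaining relations are
$$p_{jh}q_{jh}=1\quad(j\in A),\qquad p_{ih}=\xi_j(g_{ij}\mathbf e_h)\quad(i,j\in A,\ i<j).$$
The data primes of tokens outside $A$ generate a free commutative direct factor, which contributes no units. The other factor is trivial if $A=\varnothing$, and is $\mathbb Z^d$ if $|A|=1$. If $A=\{i,j\}$, it is the quotient of $\mathbb Z^d\oplus\mathbb Z^d$ that identifies the two summands by the isomorphism $g_{ij}$.

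(3) The same deletion argument applies to $M_{B\cup\{R\}}$. After eliminating the generators equal to $1$, only $c$ remains. There is a relation $c^2=1$ if $J\setminus B$ is contained in some pair $\{i,j\}$, and there is no relation otherwise.

(4) By these descriptions, the primes of $P$ that act trivially on $M_{\{v\}}$ are exactly $t_j$ when $v=j$, exactly $c$ when $v=L$, and exactly the data primes when $v=R$. ∎

For $A\subseteq J$ and $x\in M$, let $\Gamma(A,x)$ be the labelled graph with vertex set $I$ and the following edges:

- a loop $(v,m)\text{—}(v,n)$ for each $v\in I$ and each relation $m=n$ in $\mathcal R_v$;
- for each token $j$, a *tether*, which is $(j,2)\text{—}(L,2)$ if $j\in A$ and $(j,2)\text{—}(R,2)$ if $j\notin A$;
- the *bridge* $(L,2x)\text{—}(R,2c)$.

The tethers and the bridge form a maximal tree.

Put $p_h=p_{1h}$ and $q_h=q_{1h}$. When $x$ is a product of these primes, define $\operatorname{vec}(x)$ as in Theorem C and write $\Gamma(x)=\Gamma(\{1\},x)$.

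**Theorem 3.2.** *For such $x$ and $x'$, the following are equivalent.*

- (i) $\operatorname{vec}(x')\in\Lambda\cdot\operatorname{vec}(x)$.
- (ii) *Slides transform $\Gamma(x)$ into $\Gamma(x')$, keeping the names of the vertices.*
- (iii) *$\Gamma(x)$ and $\Gamma(x')$ are equivalent.*

Clearly (ii) implies (iii). We prove (i)⇒(ii) in Section 4 and (iii)⇒(i) in Section 6.

## 4. Realizing the matrices by slides

For $v\in I$ and $\mu\in M$, write $[v,\mu]$ for the position $(v,2\mu)$ of an end. In $\Gamma(A,x)$, an end of an edge can slide over the other edges by the following steps:

- $[v,m\mu]\leftrightarrow[v,n\mu]$, over the loop for a relation $m=n$ of $\mathcal R_v$;
- $[j,\mu]\leftrightarrow[L,\mu]$ or $[j,\mu]\leftrightarrow[R,\mu]$, over the tether of $j$, according to where it is attached;
- $[L,x\mu]\leftrightarrow[R,c\mu]$, over the bridge.

Going along the tether of $j$, around the loop at $j$, and back applies the relation $t_j=1$ at the vertex to which $j$ is tethered.

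Write $\sim$ for the relation generated by slides. Sliding the $L$-end of the bridge gives
$$\Gamma(A,x)\sim\Gamma(A,x')\qquad\text{whenever }x=x'\text{ in }M_{A\cup\{L\}}.\tag{1}$$

**Lemma 4.1.** *Let $i\ne j$ be tokens, and let $x$ be a product of primes $p_{ih},q_{ih}$. In $\Gamma(\{i\},x)$, the positions $[R,1]$ and $[L,1]$ are joined by steps that do not use the tether of $j$. Consequently $\Gamma(\{i\},x)\sim\Gamma(\{i,j\},x)$.*

*Proof.* Obtain $x^*$ from $x$ by interchanging $p_{ih}$ and $q_{ih}$ for every $h$. The required path is
$$[R,1]\ \longleftrightarrow\ [R,c^2x^*]\ \longleftrightarrow\ [L,c\,x\,x^*]\ \longleftrightarrow\ [L,1].$$
The first part exists because all tokens other than $i$ and $j$ are tethered to $R$, and their relations together with $\mathcal R_R$ give $c^2x^*=1$. The second part is one step over the bridge. The third exists because $cxx^*=1$ in $M_{\{i,L\}}$.

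For the last assertion, slide the $R$-end of the tether of $j$ along this path. ∎

*Proof of (i)⇒(ii).* Put $\Gamma_i(z)=\Gamma(\{i\},\xi_i(z))$. For $i<j$ we have
$$\Gamma_i(z)\ \sim\ \Gamma(\{i,j\},\xi_i(z))\ \sim\ \Gamma(\{i,j\},\xi_j(g_{ij}z))\ \sim\ \Gamma_j(g_{ij}z).$$
The outer steps use Lemma 4.1. The middle step uses (1) and Lemma 3.1(2). Since $g_{1i}=g_{1j}=1$, for $1<i<j$ we get
$$\Gamma_1(z)\sim\Gamma_i(z)\sim\Gamma_j(g_{ij}z)\sim\Gamma_1(g_{ij}z).$$
These matrices generate $\Lambda$, and $\sim$ is symmetric. Hence $\Gamma_1(z)\sim\Gamma_1(gz)$ for every $g\in\Lambda$. Finally, $\Gamma(x)\sim\Gamma_1(\operatorname{vec}(x))$ by (1). ∎

## 5. An invariant of trees of $M$-sets

### States

A *state* is a quadruple $(A,B,x,y)$, where $A$ and $B$ are **disjoint** subsets of $J$, $x\in U_A$ and $y\in V_B$. A state $(A',B',x',y')$ is an *enlargement* of it if $A\subseteq A'$, $B\subseteq B'$, and $x',y'$ are the images of $x,y$. *Equivalence* of states is the equivalence relation generated by enlargement.

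**Lemma 5.1.** *If the states $(\{1\},J\setminus\{1\},\xi_1(z),c)$ and $(\{1\},J\setminus\{1\},\xi_1(z'),c)$ are equivalent, then $z'\in\Lambda z$.*

*Proof.* By Lemma 3.1(3), all the maps $V_B\to V_{B'}$ are injective. So the condition $y\ne1$ is preserved by equivalence, and it holds for the two given states. A state with $y\ne1$ has $|J\setminus B|\le2$. By disjointness, it has $|A|\le2$.

Assign a $\Lambda$-orbit in $\mathbb Z^d$ to each state with $y\neq1$, as follows. If $A=\varnothing$, assign $\{0\}$. Otherwise choose $j\in A$, write $x=\xi_j(\zeta)$ with $\zeta\in\mathbb Z^d$, and assign $\Lambda\zeta$. By Lemma 3.1(2), $\zeta$ is determined by $j$, and its orbit does not depend on $j$.

An enlargement preserves this orbit. If $A\neq\varnothing$, use the same $j$ for both states. If $A=\varnothing$, then $x=1$ and both orbits are $\{0\}$. The two given states have orbits $\Lambda z$ and $\Lambda z'$. ∎

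### Graphs of $M$-sets

An *$M$-set* is a set $X$ with an action of $M$. A *generator* of $X$ is an element $o$ with $Mo=X$.

The generators of the $M$-set $M_C$ are its units, and multiplication by a unit is an automorphism of this $M$-set. So if $X\cong M_C$ and $o$ is any generator of $X$, then $\mu\mapsto\mu o$ induces an isomorphism $M_C\to X$. Every generator of $X$ is then $xo$ for a unique $x\in M_C^\times$.

A *graph of $M$-sets* $\Theta$ is a finite graph with an $M$-set $X_v$ at each vertex $v$, and a *mark* in $X_v$ for each end of an edge at $v$. If $e$ is not a loop, we write $e_v$ for its mark at the endpoint $v$. The *total set* of $\Theta$ is the quotient of $\bigsqcup_vX_v$ by the smallest $M$-invariant equivalence relation that identifies the two marks of each edge.

Let $e$ have distinct endpoints $u,v$. The *contraction* $\Theta/e$ replaces $u$, $v$ and $e$ by one vertex. Its $M$-set is the quotient of $X_u\sqcup X_v$ by the identifications $\mu e_u=\mu e_v$, for $\mu\in M$. The other marks are replaced by their images. Contraction preserves the total set, and the contractions of two edges of a tree commute.

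An edge is *tight* if both its marks are generators. Suppose $e$ is tight, with $X_u\cong M_C$ and $X_v\cong M_{C'}$. Use $e_u$ and $e_v$ to identify these sets with $M_C$ and $M_{C'}$. The new $M$-set is then $M_{C\cup C'}$, and both $X_u$ and $X_v$ map onto it. Hence generators map to generators, and the other tight edges stay tight.

**Definition.** An *admissible tree* is a tree of $M$-sets with the following data and properties.

- **(T1)** Each vertex $v$ has a possibly empty set $C_v\subseteq I$, with $X_v\cong M_{C_v}$. These sets are pairwise disjoint and have union $I$.
- **(T2)** The vertices $v_L$ and $v_R$ whose sets contain $L$ and $R$ are distinct. Generators $o_L\in X_{v_L}$ and $o_R\in X_{v_R}$ are specified.
- **(T3)** The total set is a single point.

An edge joining $v_L$ to $v_R$ is called *central*. If $e$ is tight and not central, then $\Theta/e$ is admissible: give the new vertex the union of the two sets, and take the images of $o_L$ and $o_R$.

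If $e$ is tight and central, its *reading* is the state $(A,B,x,y)$ defined by
$$C_{v_L}=A\cup\{L\},\qquad C_{v_R}=B\cup\{R\},\qquad e_{v_L}=x\,o_L,\qquad e_{v_R}=y\,o_R .$$

**Lemma 5.2.** *Every admissible tree has a tight edge.*

*Proof.* Let $v$ be a vertex and $o$ a generator of $X_v$. There are at least two vertices, so by (T3) the element $o$ is identified with an element outside $X_v$. The first step in a chain of identifications shows that $o=\mu e_v$ for some $\mu\in M$ and some edge $e$ at $v$. Then $e_v$ generates $X_v$.

Choose such an edge for each vertex. A finite tree has fewer edges than vertices, so some edge is chosen by both its endpoints. That edge is tight. ∎

We can therefore contract tight edges until a tight central edge appears, and then take its reading. The next proposition shows that the result does not depend on the choices, up to equivalence.

**Proposition 5.3.** *There is a unique function $\sigma$ from admissible trees to equivalence classes of states such that, for every tight edge $e$ of $\Theta$:*

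- *if $e$ is central, then $\sigma(\Theta)$ is the class of its reading;*
- *if $e$ is not central, then $\sigma(\Theta)=\sigma(\Theta/e)$.*

*Proof.* We use induction on the number of edges. Suppose $\sigma$ has been defined, with these properties, on all trees with fewer edges than $\Theta$. Each tight edge $e$ of $\Theta$ prescribes a value $\sigma_e$ for $\sigma(\Theta)$, and there is at least one tight edge. We must show that $\sigma_e=\sigma_f$ for distinct tight edges $e$ and $f$.

*Case 1: one of them, say $e$, is central.* Then $f$ is not central. In $\Theta/f$, the edge $e$ is still tight and central, and its reading is an enlargement of its reading in $\Theta$. Hence $\sigma_f=\sigma(\Theta/f)=\sigma_e$.

*Case 2: neither is central, and together they do not form the path from $v_L$ to $v_R$.* Each edge remains tight and non-central when the other is contracted. Hence
$$\sigma_e=\sigma\big((\Theta/e)/f\big)=\sigma\big((\Theta/f)/e\big)=\sigma_f .$$

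*Case 3: they form the path from $v_L$ to $v_R$.* Say $e$ joins $v_L$ to $w$, and $f$ joins $w$ to $v_R$. Since $C_w\subseteq J$, Lemma 3.1(1) shows that $X_w$ has only one generator. Thus $e_w=f_w$. Write
$$C_{v_L}=A\cup\{L\},\qquad C_{v_R}=B\cup\{R\},\qquad e_{v_L}=x\,o_L,\qquad f_{v_R}=y\,o_R .$$
The reading of $f$ in $\Theta/e$ is $(A\cup C_w,B,x,y)$. The reading of $e$ in $\Theta/f$ is $(A,B\cup C_w,x,y)$. Both are enlargements of $(A,B,x,y)$, so $\sigma_e=\sigma_f$. ∎

We need invariance under one more kind of contraction. Call an edge $\varepsilon$ with endpoints $w,u$ *removable at $w$* if $C_w=\varnothing$ and $\varepsilon_w$ generates $X_w\cong M$. The new $M$-set in $\Theta/\varepsilon$ is then canonically $X_u$, with $\mu\varepsilon_w$ sent to $\mu\varepsilon_u$. So $\Theta/\varepsilon$ is admissible, with the data inherited from the vertices other than $w$.

**Proposition 5.4.** *If $\varepsilon$ is removable at $w$, then $\sigma(\Theta)=\sigma(\Theta/\varepsilon)$.*

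*Proof.* We use induction on the number of edges. The edge $\varepsilon$ is not central. If it is tight, Proposition 5.3 applies. So suppose that $\varepsilon_u$ does not generate $X_u$.

By Lemma 5.2, $\Theta/\varepsilon$ has a tight edge $f$. In $\Theta$, the edge $f$ has no end at $w$. Otherwise its mark in $\Theta/\varepsilon$ would be a multiple of $\varepsilon_u$, and so would not generate $X_u$. Thus $f$ has the same endpoints and marks in both trees, and is tight in both.

If $f$ is central, its two readings agree and we are done. Otherwise $\varepsilon$ is still removable at $w$ in $\Theta/f$. Proposition 5.3 and the induction hypothesis give
$$\sigma(\Theta)=\sigma(\Theta/f)=\sigma\big((\Theta/f)/\varepsilon\big)=\sigma\big((\Theta/\varepsilon)/f\big)=\sigma(\Theta/\varepsilon).\qquad∎$$

## 6. Proofs of Theorems 3.2 and C

In this section, levels are taken with respect to $S=\{2\}$. The graph $\Gamma(x)$ has a level function: its vertices and loops have level $0$, and the tethers and the bridge have level $1$. By Lemma 2.2, every graph equivalent to $\Gamma(x)$ has a level function.

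For a non-zero integer $m$, let $\overline m$ be the largest element of $M$ dividing $m$. The map $m\mapsto\overline m$ is multiplicative and ignores signs.

Let $\Delta$ be a connected labelled graph with a level function. We define a graph of $M$-sets $\Theta(\Delta)$ in two steps.

1. Keep the vertices and edges of level at most $1$. At each vertex $v$ put a copy $Mb_v$ of the $M$-set $M$, with generator $b_v$. Give the end $(v,m)$ the mark $\overline m\,b_v$.
2. Replace each component of the level-$0$ subgraph by a single vertex, carrying the total set of that component. Replace the remaining marks by their images.

The edges of $\Theta(\Delta)$ are thus the level-$1$ edges of $\Delta$. Sign changes do not affect $\Theta(\Delta)$.

**Lemma 6.1.** *Let $\Delta'$ be obtained from $\Delta$ by collapsing $\varepsilon=(w,1)\text{—}(u,m)$.*

1. *If $\ell(\varepsilon)\ne1$, then $\Theta(\Delta')\cong\Theta(\Delta)$.*
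2. *If $\ell(\varepsilon)=1$, then $w$ is a vertex of $\Theta(\Delta)$ with $X_w\cong M$. The edge $\varepsilon$ is not a loop in $\Theta(\Delta)$, its mark $\varepsilon_w$ generates $X_w$, and $\Theta(\Delta')\cong\Theta(\Delta)/\varepsilon$.*

*Proof.* Recall that $\ell(w)=\ell(\varepsilon)$.

If this level is at least $2$, the subgraph kept in the first step is unchanged.

If it is $0$, then $\varepsilon$ lies in a component of the level-$0$ subgraph. In the total set of that component, it imposes the relation $b_w=\overline m\,b_u$. Eliminating $b_w$ replaces each mark $\overline n\,b_w$ by $\overline{mn}\,b_u$. This is exactly the effect of the collapse.

If it is $1$, then $w$ is not merged with any vertex in the second step, and $\varepsilon_w=b_w$. Contracting $\varepsilon$ replaces each mark $\overline n\,b_w$ by the image of $\overline{mn}\,b_u$. Again this is the effect of the collapse. ∎

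**Lemma 6.2.** *The graph $\Theta(\Gamma(x))$ has exactly one structure of admissible tree in which $|C_v|\le1$ for every vertex $v$. For this structure, $\sigma(\Theta(\Gamma(x)))$ is the class of*
$$\big(\{1\},\ J\setminus\{1\},\ \xi_1(\operatorname{vec}(x)),\ c\big).$$

*Proof.* The underlying graph is the tree on $I$ formed by the tethers and the bridge, and $X_v=M_{\{v\}}$. Both marks of each tether are $1$. The marks of the bridge are $x$ at $L$ and $c$ at $R$.

The positions $[v,\mu]$ of Section 4 represent elements of the total set, and each step listed there is an identification in the total set. By Lemma 4.1 and the tether steps, the elements $1\in X_v$ all have the same image. This image generates the total set. It is fixed by $t_j$ because of $X_j$, by $c$ because of $X_L$, and by the data primes because of $X_R$. So the total set is a point. Taking $C_v=\{v\}$, $o_L=1$ and $o_R=1$ therefore gives an admissible tree.

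For uniqueness, note that there are $|I|$ vertices, so every $C_v$ must be a singleton. Lemma 3.1(4) forces $C_v=\{v\}$. Since $U_\varnothing$ and $V_\varnothing$ are trivial, there is only one choice of $o_L$ and $o_R$.

To compute $\sigma$, contract all the tethers, which are tight and not central. The two remaining $M$-sets are $M_{\{1,L\}}$ and $M_{(J\setminus\{1\})\cup\{R\}}$. By Lemma 3.1, the marks $x=\xi_1(\operatorname{vec}(x))$ and $c$ are units in these monoids. So the bridge is now tight, and it has the stated reading. ∎

*Proof of (iii)⇒(i) in Theorem 3.2.* Let $\Gamma(x)=\Delta_0,\Delta_1,\dots,\Delta_n=\Gamma(x')$ be a sequence of graphs, each obtained from the previous one by a move. Give $\Theta(\Delta_0)$ the admissible structure of Lemma 6.2. We carry this structure along the sequence using Lemma 6.1.

- A sign change, or a collapse or expansion of an edge of level other than $1$, gives an isomorphic graph of $M$-sets. Transport the structure by the isomorphism.
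- Suppose an edge $\varepsilon$ of level $1$ is collapsed. Then $X_w\cong M$. This forces $C_w=\varnothing$, because some prime acts trivially on $M_C$ whenever $C\ne\varnothing$. So $\varepsilon$ is removable at $w$, and the contraction inherits an admissible structure.
- Suppose an edge $\varepsilon$ of level $1$ is created by an expansion. Contracting $\varepsilon$ in the new graph of $M$-sets gives the old one. So the new graph is a tree with the same total set. Put $C_w=\varnothing$ and keep all other data. The result is admissible, and $\varepsilon$ is removable at $w$.

By Proposition 5.4, $\sigma$ is constant along the sequence. Every $C_v$ has at most one element throughout, so the final structure on $\Theta(\Gamma(x'))$ is the one in Lemma 6.2. The states given by that lemma for $x$ and $x'$ are therefore equivalent. Lemma 5.1 gives $\operatorname{vec}(x')\in\Lambda\cdot\operatorname{vec}(x)$. ∎

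*Proof of Theorem C.* Choose distinct primes $\rho_v\notin P\cup\{2\}$ for $v\in I$, and put
$$G(x)=\pi_1\big(\operatorname{Rose}(\Gamma(x))\big).$$
This group has a presentation of the required form. The letter $s_0$ corresponds to the bridge, with $m_0=2\rho_L$ and $n_0=2c\rho_R$. The other exponents do not depend on $x$, and each is a positive multiple of some $\rho_v$. The construction is effective.

If $\operatorname{vec}(x')\in\Lambda\cdot\operatorname{vec}(x)$, then $G(x)\cong G(x')$ by Theorem 3.2 and Lemma 2.3(1).

Conversely, suppose that $G(x)\cong G(x')$. Killing $a$ maps these groups onto a non-abelian free group, so Theorem 2.1 applies and the two roses are equivalent. By Lemma 2.3(2), so are $\Gamma(x)$ and $\Gamma(x')$. Theorem 3.2 completes the proof. ∎

## 7. Proofs of Theorem A and Corollary B

Let $H$ be a group given by a finite presentation, and let $F$ be the free group on its generators. The matrices
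$$Y=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad W=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a free group. Sending the generators of $F$ to distinct conjugates $W^iYW^{-i}$ therefore embeds $F$ in $SL_2(\mathbb Z)$, with every generator unipotent. We identify $F$ with its image.

For $n\ge2$, let $\Lambda_n(H)\le GL_{4n}(\mathbb Z)$ be generated by the following finitely many linear automorphisms of $\operatorname{Mat}_2(\mathbb Z)^n=\{(Z_1,\dots,Z_n)\}$. Each fixes the coordinates that are not mentioned.

- (a) $(Z_i,Z_{i+1})\mapsto(Z_if,\ f^{-1}Z_{i+1})$, where $1\le i<n$ and $f$ is a generator of $F$.
- (b) $Z_1\mapsto Z_1\tau$, where $\tau$ is a defining relator of $H$.

**Lemma 7.1.** *Two tuples in $F^n$ lie in the same $\Lambda_n(H)$-orbit if and only if the products of their entries are equal in $H$.*

*Proof.* The generators and their inverses preserve $F^n$ and the image of the product in $H$.

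Conversely, $\Lambda_n(H)$ contains the map (a) for every $f\in F$. These maps carry $(f_1,\dots,f_n)$ to $(f_1\cdots f_n,1,\dots,1)$. Now apply (a) with $i=1$ and $f$, then (b), then (a) with $i=1$ and $f^{-1}$. The composite multiplies $Z_1$ on the right by $f\tau f^{-1}$ and fixes the other entries. So $Z_1$ can be multiplied by any element of the kernel of $F\to H$. ∎

**Lemma 7.2.** *Let $E$ be a computably enumerable equivalence relation on $\mathbb N$. There are a finitely generated group $\Lambda\le GL_{16}(\mathbb Z)$ and vectors $z_0,z_1\in\mathbb Z^{16}$, with $z_1\ne0$, such that*
$$z_0+k'z_1\in\Lambda\,(z_0+kz_1)\iff k\mathrel Ek'\qquad(k,k'\in\mathbb N).$$

*Proof.* We first use the embedding method of Higman, Neumann and Neumann [HNN]. Let
$$K=\langle\, \kappa_k\ (k\in\mathbb N)\mid \kappa_k=\kappa_{k'}\ \ (k\mathrel Ek')\,\rangle .$$
This is the free group on the set of $E$-classes. In the free product of $K$ with the free group on two letters $\mathsf x,\mathsf y$, put $\mathsf y_k=\mathsf x^k\mathsf y\mathsf x^{-k}$.

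The elements $\mathsf y_k$ freely generate a subgroup. So do the elements $\mathsf y_k\kappa_k$, as one sees by killing $K$. Form the HNN extension $H_1$ with stable letter $\mathsf s$ and relations $\mathsf s\,\mathsf y_k\,\mathsf s^{-1}=\mathsf y_k\kappa_k$. In $H_1$, the element $\kappa_k$ equals
$$w_k=(\mathsf x^k\mathsf y^{-1})\,(\mathsf x^{-k}\mathsf s)\,(\mathsf x^k\mathsf y)\,(\mathsf x^{-k}\mathsf s^{-1}).$$
Eliminating the $\kappa_k$ gives the computably enumerable presentation
$$H_1=\langle\,\mathsf x,\mathsf y,\mathsf s\mid w_k=w_{k'}\ \ (k\mathrel Ek')\,\rangle .$$
Since $K$ embeds in $H_1$, we have $w_k=w_{k'}$ in $H_1$ exactly when $k\mathrel Ek'$.

Higman's theorem [Hi] states that a finitely generated group with a computably enumerable set of defining relators embeds in a finitely presented group. Embed $H_1$ in a finitely presented group $H$, and choose a finite presentation of $H$ whose generators include $\mathsf x,\mathsf y,\mathsf s$. Put $\Lambda=\Lambda_4(H)$ and
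$$z(k)=\big(\mathsf x^k\mathsf y^{-1},\ \mathsf x^{-k}\mathsf s,\ \mathsf x^k\mathsf y,\ \mathsf x^{-k}\mathsf s^{-1}\big)\in F^4\subset\mathbb Z^{16}.$$
By Lemma 7.1, $z(k)$ and $z(k')$ lie in the same orbit exactly when $k\mathrel Ek'$.

Since $\mathsf x$ is a unipotent $2\times2$ matrix, $\mathsf x^{\pm k}=1\pm k(\mathsf x-1)$. Hence $z(k)=z_0+kz_1$ for fixed integer vectors $z_0$ and $z_1$. We have $z_1\ne0$ because $\mathsf x\neq1$. ∎

*Proof of Theorem A.* Take $\Lambda,z_0,z_1$ from Lemma 7.2 and apply Theorem C to $\Lambda$. Put $x_k=\xi_1(z_0)\,\xi_1(z_1)^k$, so that $\operatorname{vec}(x_k)=z_0+kz_1$. The groups $G_k=G(x_k)$ have the required form, with $\alpha=m_0\,\xi_1(z_0)$ and $\beta=\xi_1(z_1)\ge2$. They satisfy $G_k\cong G_{k'}$ if and only if $k\mathrel Ek'$. ∎

*Proof of Corollary B.* (1) Let $D\subset\mathbb N$ be computably enumerable but not computable, with $0\in D$. Let $E$ have $D$ as one class, with all other classes singletons. Then $G_k\cong G_0$ if and only if $k\in D$.

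(2) Number the finite presentations effectively, and apply Theorem A to the relation of defining isomorphic groups.

(3) The graph defining $G_k$ is a graph of free groups with cyclic edge groups. It is also a quadratic Baumslag–Solitar graph with no surface vertices. It is reduced because it has one vertex. All its labels exceed $1$, and its Bass–Serre tree is not a point or a line. It is therefore a Rips–Sela JSJ decomposition, by [F03, Theorem 2.15 and Proposition 2.17] or [Al, Theorem 1.1]. Now apply (1). ∎

## 8. Two remarks

**The number of edges.** The graph $\Gamma(x)$ has $2r+2+3rd+(d+1)\binom r2$ edges. Borisov [Bo] gave a group $H$ with $5$ generators, $12$ relators and undecidable word problem. The group $\Lambda_2(H)\le GL_8(\mathbb Z)$ has $17$ generators, so we may take $d=r=8$. By Lemma 7.1 and Theorem C, isomorphism is undecidable for one-vertex graphs with $462$ edges. We have not tried to minimize this number. For one-vertex graphs with two edges, the problem is decidable [ACK3].

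**One extra loop destroys the invariant.** Add a loop $(L,2)\text{—}(L,2)$ to $\Gamma(x)$. By Lemma 4.1, one of its ends slides to $(R,2)$. Using this new edge, each end of the bridge can apply all the relations of $M_I$, which is the trivial monoid. So both ends of the bridge slide to $(L,2)$, and the resulting graph does not depend on $x$. By Lemma 2.3(1), the groups
$$\langle\, G_k,\ s\mid s\,a^{2\rho_L}s^{-1}=a^{2\rho_L}\,\rangle\ \cong\ G_k*_{\mathbb Z}\mathbb Z^2$$
are all isomorphic to one another, whatever the relation $E$.
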